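# All-genus mirror symmetry and canonical quantum curves for local del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topological recursion on the mirror curve computes the closed Gromov–Witten invariants of $K_S$ in all genera, for every del Pezzo surface $S$. This includes degrees one and two, where $S$ does not deform to a toric weak del Pezzo surface. For the same curves we prove the canonical quantum curve conjecture of Guo and Zhang, together with their Wilson-loop conjecture, which was known for $\mathbb P^2$. Both results follow from an identification of the two quantum periods with relative invariants of $S$. No torus action on $S$ is used.

## 0. Introduction

### 0.1. History and motivation

The remodeling conjecture [BKMP] asserts that topological recursion (TR) on the mirror curve of a Calabi–Yau threefold computes its Gromov–Witten (GW) invariants. For toric threefolds it was proved by torus localization [EO15, FLZ]. Fang and Lan [FL] recently treated resolutions of type $D$.

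Consider the canonical bundle of a del Pezzo surface $S$ of degree $d$. If $d\ge3$, then $S$ deforms to a toric weak del Pezzo surface, and the toric theorem covers the closed invariants. For $d=2$ and $d=1$, the $E_7$ and $E_8$ models, there is no such deformation. Their mirror curves are known in physics [ES, BBT, KY], as are quantum versions [MY]. Their amplitudes have been computed from conjectural anomaly and gap conditions [HKP]. To our knowledge, no all-genus mirror theorem has been proved for them.

A second conjecture [ACDKV] says that the WKB periods of the quantized mirror curve compute the Nekrasov–Shatashvili (NS) free energy. For $K_S$, this free energy is a relative GW potential with a $\lambda_g$ insertion [BS]. When $-K_S$ is very ample, the quantum $A$-period was identified with two-point relative invariants in [GRZZ], by the tropical methods of [Gr].

Guo and Zhang [GZ] connect these conjectures. They evaluate the non-perturbative wave function of TR at a zero $w_*$ of the non-perturbative partition function. They conjecture that the resulting $\Psi_*$ solves the Weyl-quantized curve, that $w_*$ is a derivative of the NS free energy, and that the corrected coefficient is a Wilson loop (Conjectures 1–3 of [GZ]). For local surfaces they obtain the first two statements for toric $S$, and the third for $\mathbb P^2$. Their arguments use the topological vertex and the toric remodeling theorem.

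We argue in the opposite direction. We first compute the quantum periods, then prove the canonical quantum curve equation, and finally deduce remodeling from the blowup equation of Fu, Guo and Zhang [FGZ].

### 0.2. Gromov–Witten series and mirror curves

Let $E\subset S$ be a smooth anticanonical curve, so $d=E^2$. For a curve class $\beta$ we always write $k=\beta\cdot E$. Fix $Q\in\mathrm{Hom}(H_2(S,\mathbb Z),\mathbb C^*)$ and a logarithm $\log Q\in H^2(S,\mathbb C)$. Define
$$N_\beta=\sum_g\hbar^{2g}\int_{[\overline M_{g,(k)}(S/E,\beta)]^{\rm vir}}\lambda_g,\qquad R_\beta=\sum_g\hbar^{2g}\int_{[\overline M_{g,(k-1,1)}(S/E,\beta)]^{\rm vir}}\lambda_g\,\mathrm{ev}_1^*[{\rm pt}],$$
where the subscripts list the contact orders. Put
$$\vartheta(a;\hbar)=e^a+\sum_{k\ge2}(k-1)R_\beta Q^\beta e^{(1-k)a},$$
$$\Pi(a;\hbar)=\frac{(\log Q^E-da)^2}{2d}+\frac{12-d}{24}\hbar^2+\sum_{\beta\neq0} N_\beta Q^\beta e^{-ka}.$$
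In the Novikov variables $\mathbf Q^\beta=Q^\beta(-e^a)^{-k}$ we have $\Pi=\hbar\,\partial_aF^{\rm NS}$, with the normalization of [FGZ].

Let $a(u;\hbar)=\log u+O(u^{-2})$ solve $\vartheta(a;\hbar)=u$. The *GW periods* are
$$P_A=a(u;\hbar),\qquad P_B=-\frac1{2\pi i}\Pi(a(u;\hbar);\hbar).$$
Set $\varpi_\gamma=\partial_uP_\gamma|_{\hbar=0}$ and $\tau=\varpi_B/\varpi_A$.

We show in §2 that, for generic $Q$, the $\varpi_\gamma$ are the periods of a rational elliptic surface $u:\check S\to\mathbb P^1$ with a fibre $I_d$ at infinity. A *mirror polynomial* $H(X,Y)$ is the restriction of $u$ to a torus chart of $\check S\setminus I_d$. The *mirror curve* $\Sigma_u$ is the fibre over $u$. For $d=1$ one may use a pencil of plane sextics with two triple points, three double points and six simple points on the three coordinate lines.

Write $X=e^{-x}$ and $Y=e^{-y}$. A choice of lattice coordinates is an *admissible framing* if, on the generic fibre, $dx$ has simple zeros and has a pole at every point outside the torus. This excludes only finitely many monomials $X$. We run TR with $\omega_{0,1}=y\,dx$ and the $A$-normalized Bergman kernel, in the conventions of [GZ, §1].

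### 0.3. Main results

In the following statements, $S$ is any del Pezzo surface, $Q$ is generic, $H$ is any mirror polynomial with an admissible framing, and $|u|$ is large.

#### Remodeling

**Theorem I** (= Theorem 5.4). *Let $N^{K_S}_{g,\beta}$ be the GW invariants of $K_S$, and put $a=a(u;0)$. For $g\ge1$, the TR free energies of $\Sigma_u$ satisfy*
$$F_g=(-1)^{g-1}\sum_{\beta\ne0}N^{K_S}_{g,\beta}\,\mathbf Q^\beta+\delta_{g,1}\frac{d-6}{12}\,a+c_g,$$
*where $c_g$ is independent of $u$.*

Every nonzero curve class has $k>0$, so this determines all the invariants $N^{K_S}_{g,\beta}$.

#### Canonical quantum curve and Wilson loop

In §4.1 we construct a Weyl-ordered quantization $\widehat H$ of $H$. Its coefficients depend only on $Q$ and $\hbar$. For a reflexive Newton polygon they are the classical coefficients.

**Theorem II** (= Theorem 5.2). *The canonical wave function of $\Sigma_u$ is nonzero and satisfies*
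$$(\widehat H+\mathcal W)\Psi_*=0,\qquad \mathcal W=-e^a\,\mathcal W_1^{\rm NS}(\mathbf Q;\hbar),\qquad a=a(u;0),$$
*where $\mathcal W_1^{\rm NS}$ is the geometric NS Wilson loop. The shifted vanishing point is given by*
$$2\pi i\,w_*^+=\hbar^{-1}\big(\Pi(a;\hbar)-\Pi(a;0)\big).$$

After the rescaling $Q^E=1$, the prefactor $-e^a$ is $(\mathbf Q^E)^{-1/E^2}$. Thus Conjectures 1–3 of [GZ] hold for these curves; see Remark 5.3 for weak del Pezzo surfaces. For $d=1$ we omit the class $E$ from $\mathcal W^{\rm NS}_1$. It would only add a constant to $\mathcal W$, which can be subtracted from $\widehat H$.

#### Quantum periods

**Theorem III** (= Theorem 4.4). *The quantum corrections to the WKB periods of $\widehat H-u$ equal those of $P_A$ and $P_B$.*

The proof is a rigidity argument. Both systems of periods are rational in a suitable sense, satisfy a gap condition at the nodal fibres, and are small at infinity. At most one system has these properties. The use of the gap as a boundary condition comes from physics [HKP]; here we prove it on both sides.

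We do not determine $c_g$. We also do not treat open GW invariants or the formula $\partial_\hbar F^{\rm NS}=\log K_1$ proposed in [GZ].

### 0.4. Outline of the paper

In §1 we express descendants and Wilson loops through relative invariants. In §2 we construct $\check S$. In §3 we prove the rigidity lemma and check its hypotheses for the GW periods. In §4 we check them for the WKB periods. Topological recursion enters in §5.

## 1. Relative invariants, descendants and Wilson loops

We compare three kinds of invariants with a $\lambda_g$ insertion. Genus-zero comparisons of this type appear in [vGGR, FTY], and the vanishing arguments follow [BFGW].

### 1.1. Degeneration to the normal cone

Degenerate $S$ to $S\cup P_E$, where $P_E$ is a $\mathbb P^1$-bundle over $E$. The curve $E$ specializes to a section $E_\infty\subset P_E$ disjoint from $S$, with normal class $t=d[{\rm pt}]\in H^2(E)$.

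We apply the degeneration formula [Li] to one-pointed invariants containing $\lambda_g$, with the marked point constrained to $E_\infty$. Vertices mapping to $P_E$ will be called *bubbles*. Three facts are used.

1. Only trees contribute, and $\lambda_g$ factors over their vertices.
2. Every bubble has genus zero and fibre class. Indeed, if a bubble of genus $h$ dominates $E$, its Hodge bundle has a trivial subbundle, so $\lambda_h=0$. If it lies over a point and $h>0$, the obstruction bundle $\mathbb E^\vee\otimes T_E$ contributes a second factor $\lambda_h$, and $\lambda_h^2=0$.
3. After capping with its $\lambda$ class, a vertex in $S$ with $n$ contacts has dimension $n-1$.

**Lemma 1.1.** *Consider genus-zero maps of degree $l$ to $(\mathbb P^1,0)$, with $n$ labelled contacts and one interior marking. Let $t$ be the tangent weight at $\infty$. Then*
$$\mathrm{ev}_*\Big(\frac1{\zeta(\zeta-\psi)}\Big)\Big|_\infty=\frac1{\zeta^n\prod_{j=1}^l(t+j\zeta)}.$$

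*Proof.* We use Bertram's argument [Be]. Genus-zero maps to $(\mathbb P^1,0)$ are logarithmically unobstructed, so the relative graph space carries its fundamental class. It maps birationally onto the smooth space of quasimaps
$$s\longmapsto\Big[c\prod_{j=1}^n(s-s_j)^{l_j}:\sum_{j=0}^lc_js^{l-j}\Big],$$
where the $l_j$ are the contact orders. Let $\mathbb C^*$ act on $s$ with weight $\zeta$.

Near $[c:c_0]=[1:0]$, the fixed component $\{s_j=0,\ c_1=\dots=c_l=0\}$ has normal Euler class $\zeta^n\prod_j(t+j\zeta)$. The fixed locus above it is our moduli space, with normal Euler class $\zeta(\zeta-\psi)$. The two localization contributions agree. ∎

### 1.2. One-point descendants

Put $J_0=1$ and, for $\beta\ne0$,
$$J_\beta=\sum_g\hbar^{2g}\,\mathrm{ev}_*\Big(\frac{\lambda_g}{1-\psi}\cap[\overline M_{g,1}(S,\beta)]^{\rm vir}\Big).$$
Define
$$I=e^{\log Q}\sum_\beta Q^\beta u^{-E-k-1}\,E(E+1)\cdots(E+k)\,J_\beta .$$

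**Proposition 1.2.** $I=\partial_u\big(P_A\,E+2\pi i\,P_B\,[{\rm pt}]\big)$.

*Proof.* Multiplication by $E$ is restriction to $E$ followed by pushforward, so it suffices to compute $J_\beta|_E$.

An unmarked bubble of degree $l$ with $n$ contacts has dimension $l+n-1$, and its insertions are pulled back from $E$. Hence it is a simple fibre, attached to a free contact of a vertex in $S$. So every vertex in $S$ is adjacent to the marked bubble. By fact 3, a vertex of class $\beta'$ and degree $k'$ is of one of two kinds.

- It has a fixed contact of order $k'-1$ with the marked bubble, and a free simple contact. Its weight is $(k'-1)R_{\beta'}$.
- It has a single free contact. Its weight is $k'N_{\beta'}$, and it puts $[{\rm pt}]$ on the marked bubble. There is at most one such vertex.

If there are $n$ vertices of the first kind, the marked bubble has degree $k-n$. Apply Lemma 1.1 and the identity $\frac1{n!}\prod_{j=k-n+1}^k(t+j)=\binom{k+t}n$. We find that $\sum_{\beta\cdot E=k}Q^\beta(t+1)\cdots(t+k)J_\beta|_E$ is the constant term, as a series in $e^{-a}$, of
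$$\vartheta(a)^{k+t}\,e^{-ta}\Big(1+[{\rm pt}]\sum_{\beta'}k'N_{\beta'}Q^{\beta'}e^{-k'a}\Big).$$
Multiply by $e^{\log Q}u^{-k-t-1}$ and sum over $k$. Lagrange inversion gives $\partial_ua\cdot(1-[{\rm pt}]\,\partial_a\Pi)$, evaluated at $a=a(u;\hbar)$. ∎

### 1.3. Wilson loops

We use the definition of Guo, Wang and Wu, recalled in [GZ, §6.1]. Let $\overline Y=\mathbb P(\mathcal O\oplus K_S)$ have fibre class $f$ and infinity section $D_\infty$. Give $K_S$ the weight $\lambda=-\hbar$. Then
$$\mathcal W_1^{\rm NS}=\sum_{g,\beta}\mathbf Q^\beta\int_{[\overline M_{g,1}(\overline Y,\beta+f)]^{\rm vir}}(-1)^g\lambda_g\Lambda_g^\vee(\hbar)\,\mathrm{ev}^*\big([D_\infty]\,[{\rm pt}]_S\big).$$
The term $\beta=0$ is $1$. The $(-1)$-curves miss a general point and contribute zero. The only other class with $k=1$ is $E$ for $d=1$, which we omit.

The next formula is the general form of the one quoted for $\mathbb P^2$ in [GZ, §6.2].

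**Proposition 1.3.** $e^a\,\mathcal W_1^{\rm NS}=\vartheta(a;\hbar)$.

*Proof.* Let $k\geq2$. A fixed curve in $\overline Y$ consists of a curve in the zero section and one simple fibre. Components of positive genus in $D_\infty$ contribute zero, as in fact 2. The fibre contributes $1/(\lambda-\psi)$. So the coefficient of $\mathbf Q^\beta$ is
$$\sum_g\int_{[\overline M_{g,1}(S,\beta)]^{\rm vir}}(-1)^g\lambda_g\Lambda^\vee_g(\hbar)\,\frac{\mathrm{ev}^*[{\rm pt}]}{\lambda-\psi}\;e_\lambda(-R\pi_*f^*K_S).$$
Degenerate $K_S$ to the bundle which is trivial on $S$ and equals $\mathcal O(-E_\infty)$ on $P_E$. Each node gives a factor $\lambda$. By Mumford's relation, a vertex of genus $g$ in $S$ carries $\hbar^{2g}\lambda_g/\lambda$.

An unmarked bubble of degree $l$ with $n$ contacts carries the Euler class of a bundle of rank $l-1$. By dimension, $n=1$ and its insertion is $[{\rm pt}]$. Its value is $(-1)^{l-1}/l^2$ [vGGR].

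Suppose the marked bubble $C$ has degree $l\ge2$, with marking $p$. Then $H^0(C,f^*\mathcal O(-1)(p))=0$. Hence the tangent line at $p$ is a subbundle of $H^1(C,f^*\mathcal O(-1))$, and it cancels the denominator $\lambda-\psi$. The remaining integrand has degree at most $l-1$ on a space of dimension $l+n-1$, so the integral vanishes. Thus the marked bubble is a simple fibre, of value $1/\lambda$.

By fact 3 there is one vertex in $S$. It has a fixed simple contact and a free contact of order $l=k-1$. The two contact points satisfy $p_2+l\,p_1=\text{const}$ on $E$, so its invariant is $l^2R_\beta$. The total is $(-1)^{l-1}l\,R_\beta$. Substituting $\mathbf Q^\beta=Q^\beta(-e^a)^{-k}$ gives the claim. ∎

## 2. The mirror elliptic surface

We extract a rank-two system from the second structure connection [Du] of $S$, and show that it comes from an elliptic surface.

### 2.1. The quantum connection

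Let $\star$ be the small quantum product at $Q$, and let $U=E\star$. Let $\mu$ act on $H^{2p}(S)$ by $p-1$. For $\phi\in H^{2p}(S)$ put $L_0\phi=\phi$, and
$$L_\beta\phi=\mathrm{ev}_{2*}\Big(\frac{\mathrm{ev}_1^*\phi}{1-\psi_2}\cap[\overline M_{0,2}(S,\beta)]^{\rm vir}\Big).$$
Define
$$\Phi_l(\phi)=e^{\log Q}\sum_\beta Q^\beta\,\frac{\Gamma(E+k+l-p+1)}{\Gamma(E)}\,u^{-E-k-l+p-1}L_\beta\phi .$$
The Gamma quotient is a power series in $E$. For $D\in H^2(S)$, the quantum differential equation gives
$$\Phi_{l+1}=-\partial_u\Phi_l,\qquad \partial_D\Phi_l(\phi)=\Phi_{l+1}(D\star\phi),\qquad \partial_u\Phi_0\circ(u-U)=\Phi_0\circ\mu. \tag{2.1}$$

Put $\Phi_A=(E,\Phi_0)/d$ and $\Phi_B=(1,\Phi_0)/2\pi i$, using the Poincaré pairing. Proposition 1.2 gives $\Phi_\gamma(1)=\varpi_\gamma$. Set $\nu_\gamma=\Phi_\gamma({\rm pt})$ and $G=(u-U)^{-1}$. Since $\mu$ vanishes on $H^2(S)$,
$$\partial_u\begin{pmatrix}\varpi\\ \nu\end{pmatrix}=\begin{pmatrix}-({\rm pt},G1)&(1,G1)\\-({\rm pt},G\,{\rm pt})&({\rm pt},G1)\end{pmatrix}\begin{pmatrix}\varpi\\ \nu\end{pmatrix}.\tag{2.2}$$
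Moreover, every $u$-derivative of $\Phi_\gamma(\phi)$ is a combination of $\varpi_\gamma$ and $\nu_\gamma$. Its coefficients are rational, with poles only at eigenvalues of $U$.

The system (2.2) is traceless and regular singular at infinity. At a simple eigenvalue its residue is nilpotent. By (2.1), its monodromy in the basis $A,B$ is locally constant in $\log Q$. Comparing $\varpi_A^2\tau'\sim-\frac d{2\pi i}u^{-3}$ with $(1,G1)\sim du^{-3}$, we obtain
$$\varpi_A\nu_B-\varpi_B\nu_A=-\frac1{2\pi i},\qquad \varpi_A\varpi_B'-\varpi_B\varpi_A'=-\frac{(1,G1)}{2\pi i}.\tag{2.3}$$

### 2.2. Genus zero

Let $\mathbf q=e^{2\pi i\tau}$, and let $E_4,E_6$ be the normalized Eisenstein series.

**Proposition 2.1.** *For generic $Q$, the $12-d$ eigenvalues $v_i$ of $U$ are distinct. The series $g_2=E_4(\mathbf q)\varpi_A^{-4}$ and $g_3=E_6(\mathbf q)\varpi_A^{-6}$ are polynomials in $u$ of degrees $4$ and $6$, and*
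$$g_2^3-g_3^2=1728\,Q^E\det(u-U).$$

Consequently $2\pi i\varpi_A$ and $2\pi i\varpi_B$ are the periods of a rational elliptic surface $\check S$ in Weierstrass form. It has nodal fibres over the $v_i$ and a fibre $I_d$ at infinity.

*Proof.* For $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$ this is the toric mirror theorem [Gi]. We now pass from $S$, with $d\ge2$, to its blowup at a general point $p\in E$; compare [Ba]. Hats refer to the blowup, $e$ is the exceptional class, and $\hat Q^{\beta-je}=Q^\beta m^j$. We set $\hbar=0$ throughout. The assertions are algebraic in $\hat Q$, so it suffices to treat generic $Q$ and small $m\ne0$.

*The region near infinity.* A curve containing $e$ has a contact at $p$. Together with the linear equivalence satisfied by the contact points, this is impossible for general $p$ and a general fixed contact, unless the class is a multiple of $e$. So in $\hat\vartheta$ and $\hat\Pi$ only multiples of $e$ give negative powers of $m$, and the terms with $j=0$ are those of $S$. Since $\hat N_{je}=(-1)^{j-1}/j^2$,
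$$\hat{\mathbf q}=Q^Ee^{-da}(1+me^a)\exp\sum_{j\ge0}\hat k\,\hat N_{\beta-je}Q^\beta m^je^{-\hat ka}.$$

Both $u\hat\varpi_A$ and the last factor are series in $1/u$ whose coefficients are polynomials in $m$. By (2.2) they converge and are close to $1$ for $|u|>r_0$, uniformly in $|m|=1$. By the maximum principle the same holds for $|m|\le1$.

Hence $\hat g_2$ and $\hat g_3$ are holomorphic for $|u|>r_0$. There $\hat{\mathbf q}$ has one simple zero, near $-1/m$, which must be an eigenvalue of $\hat U$. Also $\hat\varpi_\gamma\to\varpi_\gamma$ as $m\to0$ on the annulus $r_0<|u|<2r_0$.

*The bounded region.* The second-order equation satisfied by $\hat\varpi_\gamma$ has coefficients rational in $(u,m)$. They converge on the annulus, so they converge locally uniformly outside a finite set. Enlarge this set to contain the $v_i$ and the finite limits of the eigenvalues of $\hat U$, and surround its points by small discs.

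Outside the discs, $\hat\varpi_\gamma\to\varpi_\gamma$ along every path. The monodromy around the discs is independent of $m$, so it equals that of $S$. It therefore lies in $SL_2(\mathbb Z)$, and $\hat g_2,\hat g_3$ are single-valued and holomorphic outside the discs.

Each disc around a $v_i$ has nontrivial monodromy and so contains an eigenvalue of $\hat U$. Together with the one near $-1/m$, this accounts for all $13-d$ eigenvalues. They are thus simple, and the other discs contain none.

In a disc with eigenvalue $\hat v$, choose a symplectic basis of periods with $f_1$ and $f_2-\frac{f_1}{2\pi i}\log(u-\hat v)$ single-valued. Both are holomorphic, because the residue is nilpotent. By the argument principle $f_1$ has no zero in the disc. So $e^{2\pi if_2/f_1}$ is holomorphic with one simple zero, and it has modulus less than $1$ by the maximum principle. Thus $\hat g_2,\hat g_3$ are holomorphic in the disc, and $\hat g_2^3-\hat g_3^2$ vanishes simply at $\hat v$. The discs without an eigenvalue are treated in the same way.

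So $\hat g_2$ and $\hat g_3$ are entire. Their expansions at infinity give the degrees and the leading coefficient of the discriminant. ∎

At $v_i$, choose a symplectic basis $A_i,B_i$ with $\varpi_{B_i}/\varpi_{A_i}=\frac1{2\pi i}\log(u-v_i)+\text{holomorphic}$. Let $\mathsf e_i$ be the idempotents of $\star$, and put $\Delta_i=(\mathsf e_i,\mathsf e_i)^{-1}$. Taking residues in (2.3) gives
$$\Delta_i\,\varpi_{A_i}(v_i)^2=-1.\tag{2.4}$$

### 2.3. Mirror polynomials

By [GHK, Proposition 1.3], after blowing up nodes over infinity, $\check S$ becomes the blowup of a smooth toric surface at smooth points of its toric boundary. The strict transform $\check D$ of that boundary is the reduced fibre at infinity. The points are distinct, because the other fibres are irreducible. Any such choice is a *torus chart*, and $H$ is the restriction of $u$ to the torus.

Let $C_j$ be the exceptional curves, and let $h_j$ be the degree of $u$ on $C_j$. Let $\mathcal N$ be the Newton polygon of $H$. A general fibre misses $\check D$, which has two consequences.

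- An edge of $\mathcal N$ at lattice distance $h$ from the origin has length $h$ times the number of $C_j$ meeting its divisor, and these $C_j$ have $h_j=h$.
- The Laurent polynomials supported in $\mathcal N$ and regular along all $C_j$ are spanned by $1$ and $H$.

The form $dx\wedge dy$ extends to a symplectic form on $\check S\setminus I_d$. Hence $\omega=dx/H_y$ is a constant multiple of the Weierstrass form. The cycle $A$ vanishes at the nodes of $\check D$, where $\oint_A\omega\sim\pm2\pi i/u$. Reversing both $A$ and $B$ if necessary, we have $\oint_\gamma\omega=2\pi i\varpi_\gamma$. Since $\varpi_A=u^{-1}+O(u^{-3})$, the constant term of $H$ is zero.

**Remark 2.2.** For $d=1$, blow up $2,3,6$ points on the coordinate lines of $\mathbb P^2$, with $h=3,2,1$. For $d=2$, blow up $2,4,4$ points, with $h=2,1,1$. One relation among the points makes the sextics, respectively quartics, with these multiplicities a pencil.

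Each family has $9-d$ moduli, as does the irreducible family of rational elliptic surfaces with a marked $I_d$ fibre. So does the family $\check S_Q$, because $\partial_Dv_i$ is the eigenvalue of $D\star$ on $\mathsf e_i$. Thus these pencils give mirror polynomials for general $Q$.

## 3. Rigidity of quantum periods

We state three conditions on a deformation of the classical periods, show that they determine it, and verify them for $P_\gamma$.

### 3.1. The gap condition

Define a formal Laplace transform at $v$ by
$$\mathcal L\big(e^{v/\zeta}\zeta^{n}\big)=(-\partial_u)^{-n}\frac1{u-v}\quad\text{modulo }\mathbb C[[u-v]].$$
For $n\ge1$ the right side means $-\frac{(v-u)^{n-1}}{(n-1)!}\log(u-v)$. The map $\mathcal L$ is injective on $e^{v/\zeta}\mathbb C((\zeta))$. It turns $\zeta^{-1}$ into $-\partial_u$, and $\partial_{1/\zeta}$ into $u$.

Let $\mathcal E\in\mathbb C[[s,\hbar]]$ satisfy $\mathcal E(0;0)=v$ and $\partial_s\mathcal E(0;0)\ne0$. Put
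$$\mathcal G[\mathcal E]=\frac{\hbar\partial_s/2}{\sinh(\hbar\partial_s/2)}\int^se^{\mathcal E/\zeta}ds\,\bigg|_{s=0},$$
where the primitive is taken in $e^{\mathcal E/\zeta}\mathbb C[[s,\hbar,\zeta]]$.

Consider series $P_\gamma=P_{\gamma,0}+\sum_{n\ge2}\hbar^nP_{\gamma,n}$, linear in the cycle $\gamma$, with $P_{\gamma,0}'=\varpi_\gamma$. The conditions are as follows.

- **(P1)** For $n\ge2$, $P_{\gamma,n}=r_n\varpi_\gamma+\tilde r_n\nu_\gamma$, where $r_n,\tilde r_n\in\mathbb C(u)$ have poles only at the $v_i$ and at infinity.
- **(P2)** At each $v_i$, the singular part of $-2\pi i\,\partial_uP_{B_i}$ is $\mathcal L\,\mathcal G[\mathcal E_i]$ for some $\mathcal E_i$.
- **(P3)** For $n\ge2$, $P_{A,n}=O(u^{-2})$ and $P_{B,n}=O(\log^2u)$ as $u\to\infty$.

**Lemma 3.1.** *Conditions (P1)–(P3) determine $P_{\gamma,n}$ for all $n\geq2$.*

*Proof.* Suppose two systems agree below order $\hbar^n$. Let $\sigma_\gamma=r\varpi_\gamma+\tilde r\nu_\gamma$ be their difference at that order.

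The classical term of $\mathcal G[\mathcal E]$ determines $\mathcal E_0=\mathcal E(s;0)$. Changing $\mathcal E$ by $\hbar^j\epsilon(s)$ changes $\mathcal G$, to leading order, by
$$\hbar^j\zeta^{-1}\int^0\epsilon\,e^{\mathcal E_0/\zeta}ds\ \in\ \hbar^je^{v/\zeta}\mathbb C[[\zeta]].$$
This expression determines $\epsilon$. Hence the two series $\mathcal E_i$ agree below order $n$, and $\sigma_{B_i}'$ has at most a simple pole and a logarithm at $v_i$.

So $\sigma_{B_i}$ and its monodromy variation $\sigma_{A_i}$ grow at most logarithmically. By (2.3), the same holds for $r$ and $\tilde r$ up to a further logarithm. They are therefore polynomials.

At infinity, $\tilde r=-2\pi i(\varpi_A\sigma_B-\varpi_B\sigma_A)$ tends to zero, so $\tilde r=0$. Then $r=\sigma_A/\varpi_A$ tends to zero, so $r=0$. ∎

### 3.2. The Gromov–Witten periods

**Proposition 3.2.** *The GW periods satisfy (P1)–(P3).*

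*Proof.* Condition (P3) is clear from the definitions.

*Condition (P1).* Let $\Omega_{g,n}$ be the GW classes of $S$ at $Q$, and let $\phi_\alpha,\phi^\alpha$ be dual bases. Put
$$V(\zeta)=1+\sum_{g\ge1}\hbar^{2g}\sum_\alpha\phi^\alpha\int_{\overline M_{g,1}}\frac{\lambda_g\,\Omega_{g,1}(\phi_\alpha)}{\zeta(\zeta-\psi)}=1+\sum_{l\ge2}V_l\,\zeta^{-l},\qquad V_0=1.$$
The comparison of descendants and ancestors [CG, Appendix 2] holds with a $\lambda_g$ insertion. Modulo a degree-zero term in $H^4(S)$, it gives $\sum Q^\beta J_\beta=\sum Q^\beta L_\beta V(1)$. The coefficient of $Q^{\beta'}$ in $V_l$ lies in $H^{2(l-k')}(S)$. Therefore $I=\sum_l\Phi_l(V_l)$, and Proposition 1.2 gives
$$\partial_uP_\gamma=\sum_l(-\partial_u)^l\,\Phi_\gamma(V_l).\tag{3.1}$$

We claim that
$$P_\gamma-P_{\gamma,0}=-\sum_{l\ge2}(-\partial_u)^{l-1}\Phi_\gamma(V_l).$$
It remains to compare constants at infinity. For $l\ge1$, every $\Phi_l(\phi)$ with $\phi$ homogeneous tends to zero, except that $\Phi_1({\rm pt})\to[{\rm pt}]$. The coefficient of $[{\rm pt}]$ in $V_2$ comes only from genus one and degree zero. It equals $\hbar^2\chi(S)/24=\hbar^2(12-d)/24$, which is the constant in $\Pi$. The claim follows, and §2.1 gives (P1).

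*Condition (P2).* The theory is semisimple. By Teleman's theorem [Te], in the conventions of [PPZ], it is obtained from its topological part by the action of the matrix $\mathsf R(\zeta)$ with
$$[\mathsf R,U]=\zeta(\zeta\partial_\zeta+\mu)\mathsf R,\qquad \mathsf R(0)=1,\qquad \mathsf R^*(\zeta)\mathsf R(-\zeta)=1.$$
With $\lambda_g$ inserted, only trees contribute.

Let $\mathbf t(\psi)=\sum t_i(\psi)\mathsf e_i$ be the total input at a half-edge, namely the translation plus all branches. Then $t_i=O(\psi^2)+O(\hbar^2)$. Put $\mathbf p=\sum p_i\mathsf e_i$, where
$$p_i(\zeta)=\sum_{g,n}\frac{(\hbar^2\Delta_i)^g}{n!}\int_{\overline M_{g,n+1}}\frac{\lambda_g\prod_{j=1}^nt_i(\psi_j)}{\zeta-\psi_0}.$$
Write $[\ ]_-$ for the polar part in $\zeta$. The leg rule, and then the translation and edge rules, give
$$\zeta V-\zeta=[\mathsf R(-\zeta)\mathbf p]_-,\qquad \mathbf t(-\zeta)=\zeta(\mathsf R^*(\zeta)1-1)-\mathbf p+\mathsf R^*(\zeta)[\mathsf R(-\zeta)\mathbf p]_- .$$
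Hence the $\mathsf e_i$-component of $\zeta\,\mathsf R^*(\zeta)V(\zeta)$ is $\mathcal J_i=\zeta+t_i(-\zeta)+p_i(\zeta)$.

Write $t_i=\sum t_{i,n}\psi^n$, and let $W(s)$ solve $W=s+\sum t_{i,n}W^n/n!$. If $t_i$ is replaced by $t_i+s$, the genus-zero part of $\mathcal J_i$ becomes $\int^se^{W/\zeta}ds$. Indeed, both have $s$-derivative $e^{W/\zeta}$, and they agree when $W=0$.

The $\lambda_g$ formula [FP] says that
$$\int_{\overline M_{g,n}}\lambda_g\prod\psi_j^{a_j}=b_g\int_{\overline M_{0,n+2g}}\prod\psi_j^{a_j},\qquad \sum_g b_gc^{2g}=\frac{c/2}{\sin(c/2)}.$$
Therefore
$$\mathcal J_i=\frac{c\,\partial_s/2}{\sin(c\,\partial_s/2)}\int^se^{W/\zeta}ds\,\bigg|_{s=0},\qquad c^2=\hbar^2\Delta_i.$$
Rescale $s$ by $\varpi_{A_i}(v_i)$. By (2.4), we get $\varpi_{A_i}(v_i)\,e^{v_i/\zeta}\mathcal J_i=\mathcal G[\mathcal E_i]$ with $\mathcal E_i=v_i+W$.

Finally, consider the last equation of (2.1), transformed by $\mathcal L^{-1}$. Up to a scalar, its only formal solution with exponential factor $e^{v_i/\zeta}$ is $\phi\mapsto\zeta e^{v_i/\zeta}(\mathsf e_i,\mathsf R^*(\zeta)\phi)$. Evaluating at $\phi=1$ fixes the scalar, so the singular part of $-2\pi i\,\Phi_{B_i}(\phi)$ is
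$$\varpi_{A_i}(v_i)\,\Delta_i\;\mathcal L\big(\zeta e^{v_i/\zeta}(\mathsf e_i,\mathsf R^*(\zeta)\phi)\big).$$
Substituting this into (3.1) gives (P2). ∎

## 4. The quantum mirror curve

We quantize $H$ and check the same three conditions for its WKB periods. We use $\hat y=\hbar\partial_x$, Weyl ordering, and $\mathsf q=e^{-\hbar}$. In this section $\star$ denotes the Moyal product.

### 4.1. Quantization

For each $C_j$, choose lattice coordinates $(X_j,Y_j)$ in which the blown-up point is $X_j=0$, $Y_j=m_j$. A Laurent polynomial is regular along $C_j$ if and only if, for each $n>0$, its coefficient of $X_j^{-n}$ is divisible by $(Y_j-m_j)^n$. Following the pattern of [MY], we deform this condition to
$$\text{the coefficient of }X_j^{-n}\text{ is divisible by }\prod_{i=0}^{n-1}\big(Y_j-m_j\mathsf q^{\,i-(n-1)/2}\big).\tag{4.1}$$

**Lemma 4.1.** *There is a unique $H_\hbar=H+O(\hbar^2)$, supported in $\mathcal N$, which satisfies (4.1), has zero constant term, and has the same vertex coefficients as $H$.*

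*Proof.* There are $\sum_jh_j(h_j+1)/2$ linear conditions over $\mathbb C[[\hbar^2]]$. By Pick's formula and §2.3, $\mathcal N$ has one more lattice point than this. At $\hbar=0$ the solution space has dimension two.

The conditions with $n=h_j$ form a square system in the boundary coefficients. They prescribe the roots of each edge polynomial, and the product of these roots is independent of $\hbar$. So this square system has a nonzero solution with the classical vertex coefficients, unique up to scale.

Its equations are therefore dependent, and the rank of the full system cannot exceed its rank at $\hbar=0$. Hence the solutions form a free module of rank two which specializes onto $\langle1,H\rangle$. It contains $1$, and the two normalizations select one element. ∎

We let $\widehat H$ be the operator with Weyl symbol $H_\hbar$.

### 4.2. WKB solutions

The equation $(\widehat H-u)\psi=0$ has a formal solution
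$$\psi=e^{\frac1\hbar\int y\,dx}\,H_y^{-1/2}\,\mathsf f,\qquad \mathsf f=\exp\sum_{n\ge2}\hbar^{n-1}\int\rho_n,$$
unique up to a scalar. The $\rho_n$ are rational forms on $\Sigma_u$, depending rationally on $u$. For any expression of this shape we call $\mathsf f$ its *amplitude*.

Let $z_0$ be a zero of $dx$. Then $y$ is a local coordinate at $z_0$. The formal Gaussian integral $\int\psi\,e^{-xy/\hbar}dx$ has the form
$$\text{const}\cdot e^{-\frac1\hbar\int x\,dy}\,H_x^{-1/2}\,\tilde{\mathsf f},\qquad \tilde{\mathsf f}=(1+\hbar\mathcal D_1+\cdots)\mathsf f,$$
where the $\mathcal D_n$ are differential operators with meromorphic coefficients. This transform sends $(x,\hbar\partial_x)$ to $(-\hbar\partial_y,y)$.

Call a meromorphic amplitude *regular at $z_0$* if all coefficients of $\tilde{\mathsf f}$ are holomorphic there. Regular amplitudes form a $\mathbb C[[\hbar]]$-module. The first nonzero coefficient of a regular amplitude is holomorphic at $z_0$.

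**Lemma 4.2.** *For generic $u$, the WKB amplitude is meromorphic and regular at each zero of $dx$, and holomorphic elsewhere on $\Sigma_u$. The same holds if $u$ is replaced by a series $u+O(\hbar^2)$.*

*Proof.* At a zero of $dx$ we have $H_x\ne0$, so the transformed equation has a holomorphic WKB solution. Transforming back gives a scalar multiple of $\psi$. At the other points of the torus, $H_y\ne0$.

It remains to consider a point of $C_j$. By admissibility, $x$ is an affine function of $\log X_j$ and $\log Y_j$ in which $\log X_j$ has a nonzero coefficient $c$. Put $\xi=e^{x/c}$, a local equation of $C_j$. Conjugation by the exponential of a quadratic polynomial in $x$ turns $\log(Y_j/m_j)$ into $\pm\hbar\,\xi\partial_\xi$. Conjugate also by $\xi^{1/2}$.

A term of $\widehat H$ of order $-n$ in $\xi$ then becomes
$$\xi^{-n}\,g\big(\hbar(\xi\partial_\xi-\tfrac{n-1}2)\big).$$
By (4.1), the last factor vanishes at $\xi\partial_\xi=0,1,\dots,n-1$. Since $\xi^{-n}\prod_{i<n}\hbar(\xi\partial_\xi-i)=(\hbar\partial_\xi)^n$, the operator has a holomorphic symbol in Darboux coordinates $(\xi,\eta)$ along $C_j\setminus\check D$. Its principal symbol is $u$.

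For generic $u$ the fibre is transverse to $C_j$, so this operator has a holomorphic WKB solution. The factor $\xi^{1/2}$ matches $H_y^{-1/2}$. ∎

In particular, the $\rho_n$ have no residues. Define
$$P^{\rm WKB}_\gamma=P_{\gamma,0}+\frac1{2\pi i}\sum_{n\ge2}\hbar^n\oint_\gamma\rho_n.$$
The classical term differs from $\frac1{2\pi i}\oint_\gamma y\,dx$ by a constant.

### 4.3. The WKB periods

Expand
$$\exp_\star(H_\hbar/\zeta)=e^{H/\zeta}\sum_{n,l}\hbar^n\zeta^{-l}f_{n,l}.$$
Each $f_{n,l}$ is supported in $l\mathcal N$. The Weyl symbol of $(u-\widehat H)^{-1}$ is $r=\sum\hbar^n(-\partial_u)^l\big(f_{n,l}/(u-H)\big)$.

**Lemma 4.3.** *We have*
$$\partial_uP_\gamma^{\rm WKB}=\frac1{2\pi i}\sum_{n,l}\hbar^n(-\partial_u)^l\oint_\gamma f_{n,l}\,\omega .$$
*For an open path the same formula holds up to endpoint terms.*

*Proof.* Put $\mathsf y=\hbar\psi'/\psi$. Where $H_y\ne0$, factor $u-H_\hbar=M\star(y-\mathsf y)$ with $M$ holomorphic and invertible. Differentiating in $u$ gives
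$$r=(y-\mathsf y)^{-1}\star M^{-1}\star\partial_uM\star(y-\mathsf y)-(y-\mathsf y)^{-1}\star\partial_u\mathsf y,$$
with inverses taken for $\star$. A $\star$-commutator is a divergence, so $\mathrm{Res}_y(\cdot)\,dx$ of a commutator is exact. The first term differs by a commutator from a holomorphic symbol. Hence $\partial_u\mathsf y\,dx\equiv-\mathrm{Res}_y\,r\,dx$ modulo exact forms. ∎

**Theorem 4.4.** *We have $P_\gamma^{\rm WKB}=P_\gamma$.*

*Proof.* By Lemma 3.1 and Proposition 3.2, it suffices to check (P1)–(P3).

*Condition (P1).* The forms $\rho_n$ are of the second kind and rational in $u$. So their periods are rational combinations of $\varpi_\gamma$ and $\nu_\gamma$. On any smooth fibre we can represent cycles inside the torus and away from $H_y=0$, so the periods are holomorphic there. By (2.3), the coefficients are too.

*Condition (P2).* Only the part of $B_i$ near the node contributes to the singular part. If the node lies on some $C_j$, we use the coordinates $(\xi,\eta)$ of Lemma 4.2 instead of $(x,y)$. This changes $\mathsf y\,dx$ by a form independent of $u$.

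For $f$ holomorphic at the node, the singular part of $\int_{B_i}f\omega$ is $\varphi_f\log(u-v_i)$, where $\varphi_f=\frac1{2\pi i}\oint_{A_i}f\omega$. The series
$$\langle fe^{H/\zeta}\rangle=\int^{v_i}\varphi_f\,e^{u/\zeta}du$$
is the formal Gaussian integral at the node, and its transform under $\mathcal L$ is $-\varphi_f\log(u-v_i)$. By Lemma 4.3, the singular part of $-2\pi i\,\partial_uP^{\rm WKB}_{B_i}$ is therefore $\mathcal L\langle\exp_\star(H_\hbar/\zeta)\rangle$.

The quantum Birkhoff normal form [Sj] brings $H_\hbar$ to a $\star$-power series $\mathcal E(s;\hbar)$ in the product $s$ of two Darboux coordinates. It is reached by an affine symplectic map and by flows $\hbar^{-1}[K,\cdot\,]_\star$. These preserve the Gaussian integral, because commutators are divergences. Mehler's formula
$$\exp_\star(cs)=\frac{\exp\big(\frac2\hbar\tanh(\hbar c/2)\,s\big)}{\cosh(\hbar c/2)}$$
gives $\langle\exp_\star(cs)\rangle=\frac{\hbar/2}{\sinh(\hbar c/2)}$. Differentiating in $c$ and using linearity, we obtain $\langle\exp_\star(\mathcal E/\zeta)\rangle=\mathcal G[\mathcal E]$.

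*Condition (P3).* Near $\check D$ and away from the $C_j$, the function $f_{n,l}/H^l$ is bounded. We can represent $B$ in this region with $\int_B|\omega|=O(|u|^{-1}\log|u|)$. Lemma 4.3 and Cauchy's estimates give $\partial_uP^{\rm WKB}_{B,n}=O(u^{-1}\log u)$ in sectors. This is the required bound for $B$.

The tube over $A$ is the difference of two real tori near a node of $\check D$. On one of them $|H|<|u|$, and on the other $|H|>|u|$. Negative powers of $\widehat H$, expanded at a vertex of $\mathcal N$, have no constant term, so the second torus contributes nothing. Thus
$$\partial_uP_A^{\rm WKB}=\sum_{j\ge0}u^{-j-1}\,\mathrm{const}(H_\hbar^{\star j})=u^{-1}+O(u^{-3}).$$

It remains to show that $P^{\rm WKB}_{A,n}\to0$. Choose a vertex of $\mathcal N$ with nonzero $Y$-exponent, and shrink $A$ to a corresponding node of $\check D$. By the WKB recursion, $\rho_n/dx$ is a polynomial in ratios whose numerators are derivatives of the $\hbar$-coefficients of $H_\hbar$ and whose denominator is $H_y$. So it converges to its value for the vertex monomial alone. That value is zero, because the vertex coefficient is uncorrected and a Weyl-ordered monomial has exact Gaussian eigenfunctions. ∎

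## 5. Topological recursion

We identify the canonical wave function with the WKB solution, and then compare two vanishing equations.

### 5.1. The canonical wave function

Write $\Sigma_u=\mathbb C/(\mathbb Z+\tau\mathbb Z)$, with coordinate $z$ and base point $z=0$ outside the torus. Let $\theta$ be the odd theta function. For $l\in\mathbb C$, let $\mathfrak c$ be the chain $[0,z]+lB$, and put
$$\mathsf f^{(l)}(z)=\frac{e^{2\pi ilz}}{\theta(z)}\exp\sum_{\substack{2g-2+n>0\\ n\ge1}}\frac{\hbar^{2g-2+n}}{n!}\int_{\mathfrak c}\!\cdots\!\int_{\mathfrak c}\omega_{g,n}.$$
Up to a factor independent of $z$, the non-perturbative wave function of [GZ, §1.3] has the amplitude
$$\Psi^{\rm st}(z;w)=\sum_{l\in\mathbb Z+1/2}e^{\pi il^2\tau+2\pi il(w+1/2)}\,\mathsf f^{(l)}(z).$$
Here $w\in\hbar\mathbb C[[\hbar]]$ is the variable called $w^+$ there.

We have $\Psi^{\rm st}=1+O(\hbar)$. Shifting $l$ shows that
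$$\Psi^{\rm st}(z+1)=\Psi^{\rm st}(z),\qquad \Psi^{\rm st}(z+\tau)=e^{-2\pi iw}\,\Psi^{\rm st}(z).$$
Apart from the zeros of $dx$, its only possible pole is a simple pole at $z=0$. Put $F_g^{(n)}=\oint_B\cdots\oint_B\omega_{g,n}$. That pole is absent exactly when
$$\exp\bigg(\sum_{\substack{2g-2+n>0\\n\ge1}}\frac{\hbar^{2g-2+n}}{n!}F_g^{(n)}\Big(\frac{\partial_w}{2\pi i}\Big)^n\bigg)\theta(w)=0.\tag{5.1}$$
This equation has a unique solution $w_*^+$ [GZ, Lemma 2.1]. The wave function at this point is $\Psi_*$.

### 5.2. Regularity at the ramification points

The next lemma is a form of the regularity of the $x$–$y$ dual in [ABDKS]. We derive it from the loop equations, using a differential system in the spirit of [BE].

**Lemma 5.1.** *The amplitude $\Psi^{\rm st}$ is regular at every zero $z_0$ of $dx$.*

*Proof.* It suffices to treat each $\mathsf f^{(l)}$. Put $\Psi=e^{\frac1\hbar\int y\,dx}H_y^{-1/2}\mathsf f^{(l)}$. For a finite set $T$ of points near $z_0$ and different from it, define
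$$\Psi_T=\Psi\sum_{T=\sqcup T_\nu}\prod_\nu W(T_\nu),\qquad W(T)=\sum_{g,n}\frac{\hbar^{2g-2+n+|T|}}{n!}\int_{\mathfrak c}\!\cdots\!\int_{\mathfrak c}\frac{\omega_{g,n+|T|}(\cdot,T)}{\prod_{z'\in T}dx(z')}.$$
The first sum is over set partitions, and $\omega_{0,1}$ is omitted from the second. Set
$$\mathsf J(z')\Psi_T=\hbar\Psi_{T\cup z'}+y(z')\Psi_T,\qquad x'=x(z').$$

Let a bar denote the local involution. The linear and quadratic loop equations [BEO] say that
$$(\mathsf J(z')+\mathsf J(\bar z'))\Psi_T\quad\text{and}\quad \mathsf J(z')\mathsf J(\bar z')\Psi_T$$
are holomorphic in $x'$ at $x(z_0)$. In a small disc avoiding $T$, their only pole is at $x'=x(z)$, where
$$\mathsf J(z')\Psi_T=\frac{\hbar\Psi_T}{x'-x}+\hbar\partial_x\Psi_T+O(x'-x).$$
Put $\tilde\Psi_T=\mathsf J(\bar z)\Psi_T$. The constant Laurent coefficients of the two expressions are then $\hbar\partial_x\Psi_T+\tilde\Psi_T$ and $\hbar\partial_x\tilde\Psi_T$.

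Compute these coefficients by Cauchy's formula on the boundary of the disc, and eliminate $\tilde\Psi_T$. With $s_1=y(z)+y(\bar z)$ and $s_2=y(z)y(\bar z)$, which are holomorphic in $x$, we get
$$\big(\hat y^2-\hat y\,s_1(x)+s_2(x)\big)\Psi_T=\hbar\,(\hat y\,\mathcal R_1+\mathcal R_2).$$
Each $\mathcal R_j$ is a contour integral of series $\Psi_{T'}$ with $T'\supset T$, with coefficients holomorphic in $x$ and polynomial in $\hbar$.

Now apply the Gaussian transform of §4.2. The symbol on the left vanishes on the curve, and its $x$-derivative is nonzero at $z_0$. So on amplitudes the left side acts as $\hbar(c\,\partial_y+c_0)+O(\hbar^2)$, with holomorphic coefficients and $c(z_0)\ne0$.

Suppose all the transformed amplitudes $\tilde{\mathsf f}_T$ are holomorphic at $z_0$ below order $\hbar^n$. The usual pole bounds for $\omega_{g,n}$ bound the pole orders at order $\hbar^n$ uniformly in $T$. Let $M$ be their maximum. The equation shows that $\partial_y\tilde{\mathsf f}_{T,n}$ has pole order at most $M$ for every $T$. This is impossible if $M>0$. By induction all $\tilde{\mathsf f}_T$ are holomorphic, and $T=\varnothing$ gives the lemma. ∎

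### 5.3. The canonical quantum curve

**Theorem 5.2.** *Let $a=a(u;0)$. Then $\Psi_*\ne0$,*
$$\big(\widehat H-\vartheta(a;\hbar)\big)\Psi_*=0,\qquad 2\pi i\,w_*^+=\hbar^{-1}\big(\Pi(a;\hbar)-\Pi(a;0)\big),$$
*and $\vartheta(a;\hbar)=e^a\,\mathcal W_1^{\rm NS}$.*

*Proof.* The last statement is Proposition 1.3.

Since $\vartheta(a;\hbar)=u+O(\hbar^2)$, the WKB solution of $\widehat H-\vartheta(a;\hbar)$ can be expanded on $\Sigma_u$. Its amplitude $\mathsf f=1+O(\hbar)$ has multiplier
$$\exp\frac{2\pi i}\hbar\Big(P^{\rm WKB}_\gamma(\vartheta(a;\hbar);\hbar)-P_{\gamma,0}(u)\Big)$$
along $\gamma$. By Theorem 4.4, this equals $1$ along $A$. Along $B$ it equals $e^{-2\pi iw}$, where $2\pi iw=\hbar^{-1}(\Pi(a;\hbar)-\Pi(a;0))$. For this $w$, the amplitudes $\Psi^{\rm st}(z;w)$ and $\mathsf f$ have the same multipliers.

Suppose that $\Psi^{\rm st}=c\,\mathsf f+\hbar^n\varphi+O(\hbar^{n+1})$ with $c\in\mathbb C[[\hbar]]$. Then $\varphi$ is single-valued. By Lemmas 4.2 and 5.1, it is holomorphic except for at most one simple pole. An elliptic function with this property is constant.

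By induction, $\Psi^{\rm st}=c\,\mathsf f$ with $c=1+O(\hbar)$. In particular, $\Psi^{\rm st}$ has no pole at $z=0$. So $w$ solves (5.1), and $w=w_*^+$. ∎

**Remark 5.3.** A weak del Pezzo surface deforms to a del Pezzo surface, and the series used above are deformation invariant. Classes with $k=0$ do not contribute to the Wilson loop. So Theorem 5.2 applies to weak del Pezzo surfaces as well.

In the toric case, the curve of [GZ, §7.2] has the periods $\varpi_A,\varpi_B$ by the toric mirror theorem [Gi]. It is therefore given by a mirror polynomial, with $u=-\gamma$ in their notation. All $h_j$ equal $1$, so $H_\hbar=H$, and their scalar $\mathcal W$ is $-\vartheta$. This proves their Conjecture 3, in every admissible framing, for generic $Q$. It then holds as an identity of formal series.

### 5.4. All-genus mirror symmetry

Define $\mathcal F_0$ by $\partial_a^2\mathcal F_0=2\pi i\tau$. For $g\ge1$, put
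$$\mathcal F_g=(-1)^{g-1}\sum_{\beta\ne0}N^{K_S}_{g,\beta}\,\mathbf Q^\beta+\delta_{g,1}\frac{d-6}{12}\,a.$$

We use the NS vanishing blowup equation, proved in [FGZ, Theorem II and §1.3] for every weak del Pezzo surface. Their operator $D$ is $-\partial_a$, and their variable $z$ is $-2\pi iw$. In our notation their result reads as follows.

> *Equation (5.1), with $F_g^{(n)}$ replaced by $\partial_a^n\mathcal F_g$, holds at $2\pi iw=\hbar^{-1}(\Pi(a;\hbar)-\Pi(a;0))$.*

**Theorem 5.4.** *For every $g\ge1$, we have $\partial_aF_g=\partial_a\mathcal F_g$.*

*Proof.* At fixed $x$,
$$\partial_a(y\,dx)=\omega/\varpi_A=2\pi i\,dz=\oint_B\omega_{0,2}.$$
The variational formula [EO07] therefore gives $F_g^{(n)}=\partial_a^nF_g$ for $g\geq1$; in genus one this defines $F_1$ up to a constant. It also gives $F_0^{(n)}=\partial_a^n\mathcal F_0$ for $n\ge3$.

By Theorem 5.2, the sequences $(F_g)$ and $(\mathcal F_g)$ satisfy the same equation (5.1) at the same point $w$. In the coefficient of $\hbar^{2g-1}$, the genus-$g$ potential occurs only through the term $F_g^{(1)}\theta'(0)/2\pi i$. All other terms involve only lower genera and $w$. Since $\theta'(0)\ne0$, induction on $g$ gives $\partial_aF_g=\partial_a\mathcal F_g$. ∎
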